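\documentclass[oneside]{amsart}
\usepackage{geometry,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sym}{\mathrm{Sym}}\newcommand{\cS}{\mathcal{S}}\newcommand{\cU}{\mathcal{U}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\bv}{\mathbf{v}}\newcommand{\bw}{\mathbf{w}}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\Li}{Li}

\begin{document}

\title[An effective Sato--Tate theorem for abelian surfaces]{An Effective Sato--Tate Theorem for non-generic Abelian Surfaces over arbitrary Number Fields}
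\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Sato--Tate conjecture, with an unconditional error term, for non-generic abelian surfaces with totally real moduli over arbitrary number fields. The error is $(\log x)^{-1+o(1)}$ for all Galois types but one, where it is $(\log x)^{-1/2+o(1)}$. Already for elliptic curves over $\Q$ this doubles the known exponent.
\end{abstract}
\maketitle

\section{Introduction}

Let $E$ be an elliptic curve without complex multiplication (CM) over a number field $K$, and write its trace of Frobenius at a good prime $v$ as $2q_v^{1/2}\cos\theta_v$. The Sato--Tate conjecture predicts that the $\theta_v$ are equidistributed in $[0,\pi]$ for $\mu_{ST}=\frac2\pi\sin^2\theta\,d\theta$. It is a theorem when $K$ is totally real \cite{BGHT} or CM \cite{ACC}. Using the automorphy of symmetric powers \cite{NT}, Thorner \cite{Th1} showed that for $K=\Q$ the discrepancy of the angles with $q_v\le x$ is $O(\log\log x/\sqrt{\log x})$. Hilbert modular forms, and pairs of them, are treated in \cite{Th2}. To our knowledge no exponent of $\log x$ larger than $1/2$ has been obtained unconditionally.

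For abelian surfaces the conjecture was made explicit in \cite{FKRS}, where the surfaces are divided into a generic type $\mathbf A$ and non-generic types $\mathbf B,\dots,\mathbf F$. Johansson \cite{Joh} proved it for types $\mathbf D$ and $\mathbf F$, and for types $\mathbf B$, $\mathbf C$ and $\mathbf E$ when a certain extension of $K$ of degree at most two is totally real. (Products of two elliptic curves go back to Harris \cite{Har}.) N.~Taylor \cite{Tay} relaxed the condition on that extension, and so settled all non-generic surfaces over $\Q$. See also \cite{FG} for higher dimensions and \cite{Amr} for versions with a Chebotarev condition. These results give no rate of convergence, and outside types $\mathbf D$ and $\mathbf F$ they restrict the base field. We give a rate, and we replace the restriction by a condition on $A_{\overline\Q}$ alone.

\begin{defn}
Let $A$ be a non-generic abelian surface over a number field. If $B$ is a simple factor of $A_{\overline\Q}$ without CM, let $F_B$ be the field fixed by those $\gamma\in G_\Q$ for which there is an isogeny ${}^\gamma B\to B$ compatible with the centre of $\mathrm{End}^0(B)$. We say that $A$ has \emph{totally real moduli} if every $F_B$ is totally real.
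\end{defn}

Every surface covered by the main theorem of \cite{Joh} has totally real moduli, and so do all its base changes and twists. Write the eigenvalues of the normalised Frobenius at $v$ as $e^{\pm i\phi_1(v)},e^{\pm i\phi_2(v)}$ with $0\le\phi_1\le\phi_2\le\pi$. Let $\mu_A$ be the law of $(\phi_1,\phi_2)$ for the Haar probability measure of the Sato--Tate group.

\begin{thm}\label{main}
Let $K$ be any number field and let $A/K$ be a non-generic abelian surface with totally real moduli. Then the Sato--Tate conjecture holds for $A$. Moreover, uniformly for $x\ge16$ and intervals $I_1,I_2\subseteq[0,\pi]$,
\[
\frac{\#\{v: q_v\le x,\ \phi_1(v)\in I_1,\ \phi_2(v)\in I_2\}}{\Li(x)}=\mu_A(I_1\times I_2)+O_A(\mathcal E(x)),
\]
where
\[
\mathcal E(x)=\begin{cases}(\log\log x)^2/\log x&\text{for types }\mathbf C,\mathbf D,\mathbf E,\mathbf F,\\
(\log\log x)^3/\log x&\text{for Galois type }\mathbf B[C_1],\\
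\log\log x/\sqrt{\log x}&\text{for Galois type }\mathbf B[C_2].\end{cases}
\]
\end{thm}

Taking $A=E\times E$ gives the following.

\begin{cor}\label{ell}
Let $E$ be an elliptic curve without CM over any number field, with totally real $j$-invariant. Uniformly in the interval $I$,
\[
\#\{v:q_v\le x,\ \theta_v\in I\}=\mu_{ST}(I)\Li(x)+O_E\bigl(x(\log\log x)^2/(\log x)^2\bigr).
\]
\end{cor}

Apart from the power of $\log\log x$, this is the limit of the method: once $m$ is much larger than $\log x$, the analytic conductor of the $m$th symmetric power exceeds $x$. A better power of $\log x$ would also improve the bound of \cite{TZ} towards the Lang--Trotter conjecture. For types $\mathbf D$ and $\mathbf F$ only Hecke characters occur, and better error terms are classical. Theorem \ref{main} falls short of the full conjecture. It says nothing about generic surfaces or about moduli that are not totally real, so it does not contain all the cases of \cite{ACC} and \cite{Tay}.

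The proof has an analytic part and an automorphic part. The analytic part is a zero-free region whose width is, up to a logarithm, the reciprocal of the degree of the $L$-function, where the usual Rankin--Selberg argument gives the reciprocal of its square. The automorphic part constructs the symmetric powers over an arbitrary number field. For this we form the orbital integrals of Jacquet and Rallis \cite{JR} with local characters that do not come from a Hecke character but describe the local components of a Hilbert modular form. Our use of partial Fourier transforms and induction on the rank is modelled on the local arguments of Zhang \cite{Zha} and Beuzart-Plessis \cite{Beu}. In degree two the resulting identity reflects the classical relation between the Shimura and Doi--Naganuma lifts, for which see \cite{Coh}.

Section \ref{sec2} sets up the problem and states the automorphic input. Section \ref{sec3} contains the analytic estimates. Section \ref{sec4} proves base change for $\GL_2$ and Section \ref{sec5} deduces the automorphy of symmetric powers. Section \ref{sec6} proves Theorem \ref{main}. A reader interested only in Corollary \ref{ell} over $\Q$ may replace Sections \ref{sec4} and \ref{sec5} by \cite{NT}.

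\section{The Conjecture and the Strategy}\label{sec2}

\subsection{The Sato--Tate group and the cases}
Fix a prime $\ell$ and an isomorphism $\overline\Q_\ell\cong\C$. The group $ST_A$ is a maximal compact subgroup of the intersection of $\mathrm{Sp}_4(\C)$ with the Zariski closure of the image of $G_K$ on $V_\ell(A)$. The element $q_v^{-1/2}Frob_v$ defines a conjugacy class $s(v)$ in $ST_A$ \cite[\S2]{FKRS}. The conjecture says that the $s(v)$ are equidistributed. Equivalently,
\begin{equation}\label{weyl}
\sum_{q_v\le x}\tr r(s(v))=o(x/\log x)
\end{equation}
for every non-trivial irreducible representation $r$ of $ST_A$. In types $\mathbf B$, $\mathbf C$, $\mathbf D$, $\mathbf E$, $\mathbf F$ the identity component is respectively $\SU(2)^2$, $\mathrm U(1)\times\SU(2)$, $\mathrm U(1)^2$, $\SU(2)$, $\mathrm U(1)$. In type $\mathbf B[C_1]$ the group is connected. In type $\mathbf B[C_2]$ it has a second component, which exchanges the two factors.

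\subsection{The automorphic input}
Let $\pi$ be the unitary cuspidal representation attached to a non-CM Hilbert newform of parallel weight two over a totally real field $F$. We call $\pi$ \emph{good} if, for every totally real finite extension $L/F$, the local base changes of $\pi$ are the components of a cuspidal representation of $\GL_2(\A_L)$. Over $\Q$ this property was studied by Dieulefait \cite{Die}.

By \cite[\S3]{Gui}, which extends work of Ribet and Pyle, each non-CM factor $B$ is a geometric factor of an abelian variety of $\GL_2$-type over $F_B$. Let $\rho=(\rho_\lambda)$ be the two-dimensional compatible system of that variety. The next lemma is a variant of R.~Taylor's potential modularity argument.

\begin{lem}\label{robust}
If $F_B$ is totally real, there is a totally real field $F'\supseteq F_B$, finite and Galois over $\Q$, with the following property. Whenever $F_B\subseteq F\subseteq F'$ and $F'/F$ is cyclic, $\rho|_{G_F}$ is attached to a good $\pi$.
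\end{lem}
\begin{proof}
By \cite[Lemma 7.1.3]{ACC} there is a prime $\lambda$ with residue field $\mathbb F_p$, $p\ge7$, of good reduction, such that the image of $\bar\rho_\lambda$ contains $\SL_2(\mathbb F_p)$. As $\rho$ is totally odd, its determinant becomes cyclotomic over a totally real field. Fix an elliptic curve $E_0/\Q$ with surjective mod $3$ representation. The modular curve classifying symplectic isomorphisms $E[p]\cong\bar\rho_\lambda$, $E[3]\cong E_0[3]$ is geometrically connected and has points at every real place. By \cite{MB} it has a point $E$ over a totally real field $F'$, which we may take Galois over $\Q$.

If $L\supseteq F'$ is totally real, then $G_L$ contains all complex conjugations. Their images generate normal subgroups, so $G_L$ acts on $E[3]$ through all of $\GL_2(\mathbb F_3)$, and $\bar\rho_\lambda(G_L)\supseteq\SL_2(\mathbb F_p)$. Hence $E_L$ is modular by \cite[Theorem 3]{FLS}, and $\rho|_{G_L}$ is modular by the lifting theorem of Kisin and Gee, in the form \cite[Th\'eor\`eme 3.2.2]{BD}. For totally real $L\supseteq F$, apply cyclic descent to $LF'/L$. Local-global compatibility identifies the local components.
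\end{proof}

\begin{thm}\label{sym}
Let $\pi$ be good and let $k/F$ be any finite extension. There are a finite set $S$ of finite places of $k$ and unitary cuspidal representations $\Pi_m$ of $\GL_{m+1}(\A_k)$, $m\ge0$, such that:

1) at finite places outside $S$, $\Pi_m$ is unramified and its parameter is the restriction of $\Sym^m$ of that of $\pi$;

2) at infinite places the same equality of parameters holds on $W_\C$;

3) the conductor exponents of $\Pi_m$ at $S$ are $O(m)$.
\end{thm}

This is proved in \S\ref{sympf}.

\subsection{Some notation}
We put $\chi_m(\theta)=\sin((m+1)\theta)/\sin\theta$. We write $n(\cdot)$ and $\bar n(\cdot)$ for upper and lower unipotent matrices with two diagonal blocks, and $w_0=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The letter $\cS$ denotes a Schwartz--Bruhat space. Subscript $S$ and superscript $S$ refer to the places in and outside $S$.

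\section{Zero-free Regions and Sums over Primes}\label{sec3}

Let $\Pi_{1,m}$ and $\Pi_{2,m}$ be two families over $k$ as in Theorem \ref{sym}. Write the Satake parameters of $\Pi_{i,1}$ as $\omega_i(v)^{1/2}e^{\pm i\theta_i(v)}$, where $\omega_i$ is the central character. Assume that for no $m\ge1$ is $\Pi_{1,m}$ a twist of $\Pi_{2,m}$. Everything below applies equally if there is only one family, or none.

Let $\Lambda$ be a finitely generated group of unitary Hecke characters that are unramified outside $S$. Assume that it contains the $\omega_i$ and no non-trivial power of the norm, and let $\|\cdot\|$ be a word length on it. For $r=(a,b,\xi)$ with $\xi\in\Lambda$ put
\[
L(s,r)=L^S(s,\Pi_{1,a}\times\Pi_{2,b}\otimes\xi),\qquad d=(a+1)(b+1),\qquad X=2+d+\|\xi\|+|\im s|.
\]
Let $a_r(v)$ be the trace of the Satake parameter. Constants may depend on the families and on $\Lambda$, but not on $r$.

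If $r$ is non-trivial, then $L(s,r)$ is entire. Its conductor is $e^{O(d)}$ by \cite{BH}, and its archimedean parameters are $O(X)$. The functional equation and Phragm\'en--Lindel\"of give $|L(s,r)|\le X^{O(d)}$ for $-4\le\re s\le8$. Also $|L(2+it,r)|\ge e^{-O(d)}$. Landau's lemma \cite[\S3.9]{Tit} therefore gives, for $s=\sigma+it$ with $1/2\le\sigma\le2$,
\begin{equation}\label{landau}
\frac{L'}{L}(s,r)=\sum_{|\varrho-2-it|\le3}\frac1{s-\varrho}+O(d\log X).
\end{equation}
The sum is over zeros $\varrho$. There are $O(d\log X)$ of them, all with $\re\varrho\le1$.

\begin{prop}\label{zfr}
There is $c>0$ such that, for all $r$ with $(a,b)\ne(0,0)$, $L(s,r)$ has no zero with $\re s\ge1-c/(d\log X)$.
\end{prop}
\begin{proof}
Call a function of $(\theta_1,\theta_2)$ \emph{positive} if it is pointwise non-negative and is a finite combination of the $\chi_{2i}(\theta_1)\chi_{2j}(\theta_2)$ with non-negative coefficients. Products of positive functions are positive. Integrals are taken against $\mu_{ST}$ in each variable.

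Let $\beta+i\gamma$ be a zero with $\beta\ge1/2$. Suppose that $M$ and $G$ are positive, that $M\ge|\chi_a(\theta_1)\chi_b(\theta_2)|$ and $M(0,0)\ll d$, and that $G$ lies in a fixed finite set. Then
\[
MG+\re(a_r(v)q_v^{-i\gamma})\,G\ge0
\]
at each Satake parameter, and likewise at its powers. Both terms expand into functions $a_{r'}$ with non-negative coefficients and total degree $O(d)$. In the first, the trivial representation has coefficient $A_0=\int MG$. In the second, $r$ has coefficient $B_0=\int\chi_a^2\chi_b^2G$, and Hecke characters have total coefficient $A_1=\int\chi_a\chi_bG$. Sum the inequality against $q_v^{-n\sigma}\log q_v$ and apply \eqref{landau}, discarding every zero but the given one. For $1<\sigma\le2$ we get
\[
\frac{B_0}{\sigma-\beta}\le\frac{A_0+A_1}{\sigma-1}+O(d\log X).
\]
So it suffices to arrange that $B_0\ge(1+\delta)(A_0+A_1)$ for a fixed $\delta>0$. One then takes $\sigma-1$ to be a small multiple of $1/(d\log X)$.

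Put $M_a=5\sum_j\chi_{j-1}^2/j$, where $j$ runs over the powers of $2$ not exceeding $a+1$. Taking the largest $j\le\min(a+1,1/\sin\theta)$ and using $|\chi_{j-1}(\theta)|\ge2j/\pi$, we find
\[
M_a\ge\min(a+1,1/\sin\theta)\ge|\chi_a|.
\]
Moreover $M_a(0)\le10(a+1)$, $\int M_a\le10$ and
\[
\int M_a\chi_l^2=5\sum_j\min(j,l+1)/j\ll\log(l+2).
\]
Fix a large $l$. If $a>2l$, take $M=M_a(\theta_1)M_b(\theta_2)$ and $G=\chi_l(\theta_1)^2$. Then $B_0=l+1$, $A_1=0$ and $A_0\ll\log l$, as required. The case $b>2l$ is symmetric.

For each of the finitely many remaining pairs $(a,b)$, take $M=d$ and $G=(\chi_1(\theta_1)\chi_1(\theta_2))^{2j}$. As $j\to\infty$, $B_0/A_0\to d\ge2$. We have $A_1\le A_0$, and $A_1=0$ unless $a$ and $b$ are both even, in which case $d\ge3$. So a large fixed $j$ will do.
\end{proof}

\begin{cor}\label{pnt}
For each $C$ there is $c>0$ such that, with $D=c\log x/(\log\log x)^2$,
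\[
\sum_{q_v\le x}a_r(v)\ll x(\log x)^{-C}
\]
for all non-trivial $r$ with $d\le D$ and $\|\xi\|\le(\log x)^2$.
\end{cor}
\begin{proof}
Let $T$ be a large power of $\log x$. By Proposition \ref{zfr} and \eqref{landau}, $L'/L$ is holomorphic and $O((\log x)^3)$ for $|\im s|\le T$ and $\re s\ge1-c'/(d\log\log x)$. For $a=b=0$ the same follows from the classical zero-free region, since $\Lambda$ contains only finitely many real characters. Perron's formula bounds the sum weighted by $\log q_v$ by
\[
x(\log x)^{O(1)}\bigl(T^{-1}+x^{-c'/(D\log\log x)}\bigr).
\]
Choose $T$, then $c$, and remove the weight by partial summation.
\end{proof}

\begin{cor}\label{asai}
Suppose that $k/k_0$ is quadratic, that $\Pi_{2,m}$ is the conjugate of $\Pi_{1,m}$, and that $\xi$ is a fixed character of finite order of $k_0$. The bound of Corollary \ref{pnt} holds for the coefficients of the Asai $L$-function $L^S(s,\mathrm{As}\,\Pi_{1,m}\otimes\xi)$, provided that $m\ge1$ and $(m+1)^2\le D$.
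\end{cor}
\begin{proof}
This function and its twist by the character of $k/k_0$ are entire \cite[Theorem 4.3]{GrS}. Their product is $L(s,(m,m,\xi\circ N))$, so each inherits its zero-free region; this observation is used in \cite{Tay}. They have finite order in strips \cite{GeS}, and their local factors are those of the tensor induction up to roots of unity \cite{Hen}. So \eqref{landau} holds for them, and the same proof applies.
\end{proof}

\section{Base Change to arbitrary Number Fields}\label{sec4}

Let $\pi$ be good, with central character $\omega$. Fix a non-trivial character $\psi$ of $\A_F/F$. Let $S$ be a finite set of finite places containing those above $2$ and those where $\pi$ or $\psi$ is ramified. For an \'etale $F$-algebra $L$, let $\mathcal W_L$ be the restricted tensor product, over the places not above $S$, of the Kirillov models for $\psi\circ\Tr$ of the local base changes of $\pi$. At infinity we take smooth vectors. For $\varphi\in C_c^\infty(L_S^\times)$ put
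\[
\Theta_\varphi(W)=\sum_{Q\in L^\times}\varphi(Q)W(Q),\qquad W\in\mathcal W_L.
\]

\begin{prop}\label{bc}
1) Let $\mathsf L$ be an \'etale $F_S$-algebra of degree $n$ and let $\varphi\in C_c^\infty(\mathsf L^\times)$. There is an open subgroup $J\subseteq\GL_2(\mathsf L)$ such that, for every \'etale $F$-algebra $L$ with $L_S\cong\mathsf L$, the functional $\Theta_\varphi$ is invariant under $\GL_2(L)\cap J$.

2) For every finite extension $L/F$ there is a cuspidal representation $\pi_L$, with central character $\omega\circ N$, which is the base change of $\pi$ at all places not above $S$. Its conductor above $S$ is bounded in terms of $[L:F]$.
\end{prop}

We prove this by induction on $n$. The case $n=1$ is the automorphy of $\pi$. From now on assume 1) in degrees less than $n$.

\subsection{Orbital integrals}\label{orb}
For $v\notin S$ let $E_v=F_v\times F_v$ if $v$ is finite and $E_v=\C$ if $v$ is real. Then $\pi_v$ is attached, through the Weil representation, to a unitary character $\nu_v$ of $E_v^\times$ \cite[\S\S1--6]{JL}. It is unramified if $v$ is finite, and $\nu_v(z)=z/|z|$ if $v$ is real. Put $\mu_v=\nu_v|N_{E_v/F_v}|^{1/2}$.

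Let $Y_n$ be the variety of pairs $(P,Q)$, where $P$ is monic and separable of degree $n$ and $Q$ is a unit of $L_P=F[T]/(P)$. Write $\vartheta$ for the class of $T$. Let $V$ be a hermitian space of dimension $n$ over $E_v$ with a chosen basis. Let $G=\mathrm U(V)$, and let $\mathfrak h$ be the space of self-adjoint endomorphisms. A point $z=(X,e)\in\mathfrak h\times V$ has \emph{invariants} $(P,Q)$ if $P$ is the characteristic polynomial of $X$ and
\[
m_j:=\langle X^je,e\rangle=\Tr(\vartheta^jQ)\quad\text{for all }j.
\]
The points with given invariants in $Y_n(F_v)$, if there are any, form one free $G$-orbit. Put $\Delta(z)=\det(e,Xe,\dots,X^{n-1}e)\in E_v$. For $f\in\cS(\mathfrak h\times V)$ define
\[
O(f;P,Q)=\int_Gf(gz)\,\mu_v(\Delta(gz))\,dg,
\]
and put $O(f;P,Q)=0$ if there is no such $z$.

An $X$ with polynomial $P$ makes $V$ a hermitian line over $L_P\otimes E_v$, and its centraliser $\mathbf T$ is the norm one torus. We have $\Delta(X,ye)=N(y)\Delta(X,e)$ for $y\in L_P\otimes E_v$. So the integral over $\mathbf T$ is, up to a constant, the map $\mathcal K$ of \cite{JL} from $\cS(V)$ to the Kirillov model of the base change of $\pi_v$ to $L_P$. Thus $O(f;P,\cdot)$ is a finite sum, over the $G$-orbits of such $X$, of multiples of
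\begin{equation}\label{fibre}
\int_{G/\mathbf T}\mathcal K\bigl(f(gXg^{-1},g\,\cdot)\bigr)\,\nu_v(\det g)\,dg.
\end{equation}
In particular \emph{$O(f;P,\cdot)$ lies in that Kirillov model, and $f\mapsto O(f;P,\cdot)$ is equivariant for $\SL_2(F_v)$}, which acts on the variable $e$ by the Weil representation. At a finite place this map is surjective: take $f$ concentrated near $X$. If moreover $f$ is the characteristic function of the standard lattice and $P$ is integral with unit discriminant, it gives the normalised spherical vector.

Now take the standard $V$ at the finite places outside $S$, and arbitrary signatures at the real places. For $f\in\cS((\mathfrak h\times V)(\A^S))$ and $\Phi\in C_c^\infty(Y_n(F_S))$ put
\[
U(\Phi,f)=\sum_{(P,Q)\in Y_n(F)}\Phi(P,Q)\,O(f;P,Q)=\sum_P\Theta_{\Phi(P,\cdot)}\bigl(O(f;P,\cdot)\bigr).
\]
This converges even with absolute values inside the integrals. Indeed, the coefficients of $P$ and the $m_j$, $j<n$, are confined to a lattice. The Gram determinant $H=\det(m_{i+j})$ is a polynomial in them and does not vanish. One recovers $g$ from the matrices $(e,Xe,\dots)$ of $z$ and $gz$, so $\{g:\|gz\|\le R\}$ has volume $\ll(R\max(1,|H|_v^{-1}))^C$, with constant $1$ at almost all places. By the product formula these bounds grow polynomially on the lattice, while $f$ decays rapidly.

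\subsection{A symmetry that moves $P$}
For $b\in F$ let $\mathcal L_b$ be the operator in the variable $X$ which multiplies the Fourier transform, taken for $\psi(\tr XY)$, by $\psi(b\tr Y^2)$. It commutes with $G$ and with $\SL_2$.

Define dense open sets $Y_n^\circ\subseteq Y_n$ inductively, $Y_0^\circ$ being a point. We require that $t=\Tr Q\ne0$ and that
\[
\Tr\frac Q{T-\vartheta}=t\Bigl(T-d-t^{-1}\Tr\frac{Q'}{T-\vartheta'}\Bigr)^{-1}
\]
for a scalar $d$ and some $(P',Q')\in Y_{n-1}^\circ$. Then $(t,d,P',Q')$ are coordinates on $Y_n^\circ$.

\begin{lem}\label{flow}
Let $\Phi\in C_c^\infty(Y_n^\circ(F_S))$. If $b\in F$ is sufficiently small at $S$, then $U(\Phi,\mathcal L_bf)=U(\Phi,f)$ for all $V$ and $f$.
\end{lem}
\begin{proof}
We use induction on $n$, and treat each $t\in F^\times$ separately. Choose an adelic $e$ with $\langle e,e\rangle=t$; if there is none, both contributions vanish. Let $V'=e^\perp$, write $Xe=de+u$ with $u\in V'$, and let $X'$ be the compression of $X$ to $V'$. Then $(X',u)$ has invariants $(P',Q')$, and $\Delta(X,e)$ is a constant multiple of $\Delta(X',u)$. So the contribution of $t$ is an integral over $g\in\mathrm U(V)/\mathrm U(V')$ of sums
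\[
\sum_{d,P',Q'}\Phi(t,d,P',Q')\,O\bigl(f_g(d,\cdot);P',Q'\bigr),\qquad f_g(d,X',u)=f(gXg^{-1},ge).
\]
Since $\tr X^2=d^2+2\langle u,u\rangle/t+\tr X'^2$, the operator $\mathcal L_b$ is a product of operators in $d$, in $u$ and in $X'$. We check that each preserves the sum.

In $d$ this is Poisson summation, because the corresponding operator at $S$ fixes $\Phi$ when $b$ is small. In $X'$ it is the present lemma for $n-1$. In $u$ the operator is $\bar n(-2bt)$ in the Weil representation, and we apply Proposition \ref{bc} 1) in degree $n-1$ for each $(d,P')$. The smallness required of $b$ is uniform, because $\Phi$ is locally constant with compact support. In particular, by Krasner's lemma, the pairs $(L_{P',S},\Phi(t,d,P',\cdot))$ fall into finitely many isomorphism classes.
\end{proof}

\subsection{The real places}
Let $v$ be real and $b\ne0$. Let $\cS_0\subset\cS(\mathfrak h\times V)$ consist of the functions whose support in $X$ lies in a compact set of operators with distinct real eigenvalues. The orbital integrals of $f\in\cS_0$ vanish unless $P$ has only real roots. We show that, on the other hand, those of $\mathcal L_bf$ are plentiful for every $P$.

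The base change $\pi_\C$ of $\pi_v$ is $C^\infty(\mathbb P^1(\C))$ modulo constants \cite[Theorem 6.2]{JL}. A Schwartz function $\phi(u)$ on $\C$ has Kirillov function $Q\bar Q\,\hat\phi(Q)$. Let $\mathcal R\subseteq\pi_\C$ be the span of the $O(\mathcal L_bf;T^2+1,\cdot)$, with $V$ of signature $(1,1)$ and $f\in\cS_0$. It is stable under $\SL_2(\R)$.

\begin{lem}\label{two}
A continuous functional $\lambda$ on $\pi_\C$ that kills all translates of $\mathcal R$ by the diagonal torus of $\GL_2(\C)$ is supported on $\{0,\infty\}$.
\end{lem}
\begin{proof}
Take the form $|e_1|^2-|e_2|^2$, $e=(\sqrt t,0)$ and $X=\left(\begin{smallmatrix}\tau&-\bar\beta\\ \beta&-\tau\end{smallmatrix}\right)$. Then $\mu_v(\Delta)=t\beta$, and the eigenvalues are real and distinct when $|\beta|<|\tau|$. If $P=T^2+1$, then $|\beta|^2=1+\tau^2$ and $Q=t(1-i\tau)/2$. The group $\SU(1,1)$ is simply transitive on $\langle e,e\rangle=t$. Hence $\mathcal R$ contains
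\[
g(t)\int_{|\zeta|=1}(\mathcal L_bf_0)(\tau,\zeta\beta)\,\zeta\beta\,d^\times\zeta
\]
for all $g\in C_c^\infty(\R_{>0})$ and all $f_0\in C_c^\infty(\mathfrak h)$ supported in $|\beta|<|\tau|$. Up to a dilation, $\mathcal L_b$ is the Fourier transform preceded and followed by multiplication by a phase depending only on $\tr X^2$. So on our orbit we may arrange that $\mathcal L_bf_0=\hat p(\tau)\bar\beta\,\hat\kappa(\epsilon\beta)$. Here $p\in C_c^\infty(\R^\times)$ is arbitrary, $\kappa\in C_c^\infty(\C)$ is radial with integral $1$, and $\epsilon$ is small. Letting $\epsilon\to0$, we see that the closure of $\mathcal R$ contains all functions
\[
Q\bar Q\,g(\re Q)\,\hat p(\im Q/\re Q).
\]
Apply $\lambda$ to these and to their translates by $Q\mapsto-Q$. It follows that, over $\im u\ne0$, the Fourier transform of $\lambda$ in $\re u$ is supported at frequency $0$. So locally on $\C\smallsetminus\R$, $\lambda$ is killed by a power of $\partial/\partial\re u$. The same holds after any rotation. Hence on $\C^\times$ the distribution $\lambda$ has a density which is a polynomial in $u,\bar u$. The hypothesis is stable under $w_0$, so this density is also $|u|^{-4}$ times a polynomial in $1/u,1/\bar u$. It is therefore zero.
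\end{proof}

Let $\prod_wL_w$ be an \'etale $\R$-algebra of degree $n$. Let $x_0$ be the element equal to $0$ in the real factors and $i$ in the complex ones. Let $c=(c_w)$ have distinct real entries. Let $V=\bigoplus V_w$, where $V_w$ is a line of either sign if $w$ is real, and has signature $(1,1)$ if $w$ is complex.

\begin{lem}\label{cluster}
Let $x_j$ be generators of this algebra with $x_j-jc\to x_0$, and let $P_j$ be their characteristic polynomials. Given $f_w\in\cS_0$ for each $V_w$, there are $f_j\in\cS_0$ for $V$ such that suitable multiples of $O(\mathcal L_bf_j;P_j,\cdot)$ converge to $\bigotimes_wO(\mathcal L_bf_w;P_w,\cdot)$. Here $P_w=T$ or $T^2+1$.
\end{lem}
\begin{proof}
Let $M=\prod\mathrm U(V_w)$, and write $\mathfrak h=\mathfrak m\oplus\mathfrak m^\perp$, with $\mathfrak m$ the block diagonal part. Embed the algebra in $\mathfrak m$. Let $f=\bigl(\bigotimes f_w\bigr)\otimes f^\perp$, where $f^\perp\in C_c^\infty(\mathfrak m^\perp)$ has integral $1$. Put $f_j(X,e)=f(X-jc,e)$. This lies in $\cS_0$ for large $j$. Further, $\mathcal L_bf_j$ is the same translate of $\mathcal L_bf$, and $\int_{\mathfrak m^\perp}\mathcal L_bf=\bigotimes\mathcal L_bf_w$.

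Let $\mathfrak n$ be the off-diagonal part of $\mathrm{Lie}\,G$. The map $(Y,X_1)\mapsto e^Y(c+X_1)e^{-Y}$ is a diffeomorphism from a small neighbourhood of $0$ in $\mathfrak n\times\mathfrak m$ onto a neighbourhood $\mathcal N$ of $c$. In \eqref{fibre}, $g$ has a representative that is polynomially bounded in $j$ and $\|gXg^{-1}\|$. So the points outside $j\mathcal N$ contribute $O(j^{-C})$ in every seminorm, for every $C$. The points inside $j\mathcal N$ are the $gx_jg^{-1}$ with $g=e^{Y/j}m$, $m\in M/\mathbf T$. For these, $gx_jg^{-1}-jc$ has norm comparable to $\|Y\|+\|m(x_j-jc)m^{-1}\|$, and it tends to $[Y,c]+mx_0m^{-1}$. Multiply by $j^{\dim\mathfrak n}$ and apply dominated convergence, noting that $Y\mapsto[Y,c]$ maps $\mathfrak n$ isomorphically onto $\mathfrak m^\perp$.
\end{proof}

At a real $w$, the two signs of $V_w$ give the two halves of the Kirillov model.

\subsection{Proof of Proposition \ref{bc}}
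By induction we may assume that $L$ is a field. Translating by $L^\times$, which is dense in $\mathsf L^\times$, we may assume that $\varphi$ is supported near a point of our choice. So we may choose a small compact open set $\Omega\subset\mathsf L$ of generators such that $\Phi(P_x,Q)=1_\Omega(x)\varphi(Q)$ defines an element of $C_c^\infty(Y_n^\circ(F_S))$. Here $P_x$ is the characteristic polynomial of $x$. Let $J_0$ be a principal congruence subgroup fixing $\varphi$ in the Kirillov model of the base change of $\pi_S$ to $\mathsf L$. Fix $a\in F^\times$ with $\bar n(a)\in J_0$, and $b\ne0$ as in Lemma \ref{flow}.

\emph{Step 1.} Put $\delta(f)=U(\Phi,\bar n(a)f)-U(\Phi,f)$. If $f_v\in\cS_0$ at every real place, only totally real algebras $L_P$ contribute. Then $\delta(f)=0$, because $\pi$ is good. By Lemma \ref{flow}, $\delta(\mathcal L_bf)=0$ as well.

The finite components of $\mathcal L_bf$ are arbitrary. Multiplying one of them by characteristic functions of shrinking neighbourhoods of a given $P$, we see that the term of each $P$ vanishes separately. Take $P=P_x$ with $x\in L\cap\Omega$; such $x$ are dense in $L\otimes\R$. By Lemma \ref{cluster},
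\begin{equation}\label{kills}
\Theta_\varphi\circ\bar n(a)-\Theta_\varphi\quad\text{kills}\quad\Bigl(\bigotimes_{w\text{ complex}}\mathcal R\Bigr)\otimes\mathcal W',
\end{equation}
where $\mathcal W'$ is the product of the remaining factors of $\mathcal W_L$.

\emph{Step 2.} Let $\Gamma=\GL_2(L)\cap J_0$. The upper triangular elements of $\Gamma$ fix $\Theta_\varphi$, by the product formula. So for $\gamma\in\Gamma$ the functional $\Theta_\varphi\circ\gamma$ depends only on $y=\gamma^{-1}\infty\in\mathbb P^1(L)$; call it $\Theta_y$. We view it as a distribution on $\mathbf P=\prod_{w\text{ complex}}\mathbb P^1(\C)$, depending linearly on a vector of $\mathcal W'$. Let $D_y\subset\mathbf P$ be the set where some coordinate equals that of $y$.

Put $y_0=-1/a$. The difference $\Theta_{y_0}-\Theta_\infty$ is invariant under the elements of $\Gamma$ fixing $y_0$ and $\infty$, and these are dense in the corresponding torus at infinity. Also $\mathcal R$ is stable under real translations. So \eqref{kills} and Lemma \ref{two} show that this difference is supported on $D_{y_0}\cup D_\infty$.

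By weak approximation, the $\Gamma$-orbit of $(\infty,y_0)$ contains every rational pair $(y,z)$ close enough to it at $S$. Thus for $y,y'$ near $\infty$ at $S$, $\Theta_y-\Theta_{y'}$ is supported on $D_y\cup D_{y'}\cup D_z$ for infinitely many $z$, and hence on $D_y\cup D_{y'}$. Choose a principal congruence subgroup $J\subseteq J_0$ so small that this applies to all rational points of $J\infty$. It depends only on $\mathsf L$, $J_0$ and $a$. The restrictions of the $\Theta_y$ to the open sets $\mathbf P\smallsetminus D_y$, which cover $\mathbf P$, now glue. They give a functional $\Theta'$ on $C^\infty(\mathbf P)\otimes\mathcal W'$ that is invariant under $\Gamma'=\GL_2(L)\cap J$.

\emph{Step 3.} For vectors $W$ that are finite under a maximal compact subgroup, $g\mapsto\Theta'(gW)$ is an automorphic form on
\[
\Gamma'\backslash\GL_2(\A_L^S)=\GL_2(L)\backslash\GL_2(\A_L)/J.
\]
It has the Hecke eigenvalues of $\mathcal W_L$ and the infinitesimal character of the trivial representation. A non-zero constant term would express these eigenvalues through two algebraic Hecke characters. That is impossible, because the Galois representation of $\pi$ stays irreducible on $G_L$. So the constant term of $\Theta'$ vanishes, as does that of $\Theta_\varphi$.

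Any other Fourier coefficient of $\Theta'-\Theta_\varphi$ is supported on $D_\infty$ and transforms by a non-trivial character under translations at each complex place. An infinitesimal translation raises the order of vanishing at $\infty$, so a product of high powers of them kills the coefficient. It is therefore zero. Hence $\Theta'=\Theta_\varphi$, which proves 1).

For 2), fix one $\varphi\ne0$ for each $\mathsf L$, and take an irreducible constituent of the resulting non-zero space of cusp forms. It has a $J$-fixed vector, and there are only finitely many $\mathsf L$ of each degree. \qed

\section{Tensor Products and Symmetric Powers}\label{sec5}

Let $k/F$ be finite and totally complex. We now write $\pi$ and $\omega$ for $\pi_k$ and its central character. Let $\sigma_0$ be a unitary cuspidal representation of $\GL_{n_0}(\A_k)$. Let $S$ contain the places above the previous set and the finite places where $\sigma_0$ or $\psi$ is ramified. For every $v\notin S$ we have $\pi_v=\nu_{1,v}\boxplus\nu_{2,v}$ with unitary characters. Put $\mu_i=\nu_i|\cdot|^{1/2}$.

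\begin{prop}\label{tensor}
There is an automorphic representation $\pi\boxtimes\sigma_0$ of $\GL_{2n_0}(\A_k)$ whose component at each $v\notin S$ is $\sigma_{0,v}\nu_{1,v}\boxplus\sigma_{0,v}\nu_{2,v}$.
\end{prop}

We shall unfold the sums $U$ to the geometric side of a Kuznetsov formula for $\GL_n\times\GL_n$, obtain from it the functional equation of a triple product, and apply the converse theorem.

\subsection{Local unfolding}\label{unf}
Let $v\notin S$ and $G=\GL_n(k_v)$. Let $Z_n$ be the space of $z=(A,B,\bv,\bw)$, with $A,B\in G$, $\bv$ a row and $\bw$ a column. The group $G\times G$ acts by
\[
z\cdot(x,y)=(x^{-1}Ay,\ x^{-1}By,\ \bv x,\ y^{-1}\bw).
\]
Put $X=B^{-1}A$. The invariants of $z$ are the characteristic polynomial $P$ of $X$ and the element $Q$ with $\bv BX^j\bw=\Tr(\vartheta^jQ)$. Put $\Delta_1=\det(\bv(AB^{-1})^j)_{j<n}$ and $\Delta_2=\det(X^j\bw)_{j<n}$. For $f\in\cS(Z_n)$ define
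\begin{align*}
O(f;z)&=\int_{G\times G}\bigl(f\cdot\mu_1(\Delta_1)\mu_2(\Delta_2)\bigr)(z\cdot(x,y))\,dx\,dy,\\
\cF f(A,B,\bv,\bw)&=|\det B|\int f(A,B,\bv_1,\bw_1)\,\psi(\bv B\bw_1+\bv_1B\bw)\,d\bv_1\,d\bw_1.
\end{align*}
The first is the orbital integral of \S\ref{orb}, in the split case, of the function
\[
\int_G f(BX,B,\bv B^{-1},\bw)\,\mu_1(\det B)^{-1}dB.
\]
On this function $\cF$ induces the action of $w_0$ in the Weil representation. So the global sums $U(\Phi,f)$ converge as before, and
\begin{equation}\label{w0}
O(\cF f;P,\cdot)=w_0\,O(f;P,\cdot).
\end{equation}

For $t=(t_1,t_2)\in(k_v^\times)^2$ and $z'=(A',B',\bv',\bw')\in Z_{n-1}$ put
\[
z_t(z')=\bigl(n(B'\bw')\diag(A',t_1)\,\bar n(\bv'B'),\ \diag(B',t_2),\ {}^te_n,\ e_n\bigr).
\]
Every $z$ with $\bv A\bw=t_1$ and $\bv B\bw=t_2$ is equivalent to such a point. Computing $\bv(TA^{-1}-B^{-1})^{-1}\bw$ by a Schur complement shows that the invariants of $z_t(z')$ and $z'$ are related by
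\begin{equation}\label{cf}
\Bigl(\Tr\frac{\vartheta Q}{T-\vartheta}\Bigr)^{-1}=\frac T{t_1}-\frac1{t_2}-T\,\Tr\frac{Q'}{T-\vartheta'}.
\end{equation}
Write $d(a)=\diag(1,\dots,1,a)$, and let $\kappa,\kappa'$ run over the standard maximal compact subgroup. Define
\[
f_t(z')=\int f\bigl(z_t(z')\cdot(n(u)d(a)\kappa,\ \bar n(u')d(b)^{-1}\kappa')\bigr)\,\mu_1(a\det\kappa)\,\mu_2(b/\det\kappa')\,|ab|^{n-1},
\]
the measure being $du\,du'\,d^\times a\,d^\times b\,d\kappa\,d\kappa'$. The argument of $f$ bounds $a$, $b$ and $t_2/ab$, and then bounds all the other variables polynomially. So $f_t\in\cS(Z_{n-1})$. If $f$ is the characteristic function of the integral points and the $t_i$ are units, the same is true of $f_t$. Since $\Delta_i(z_t(z'))=(-t_1)^{n-1}\Delta_i(z')$, the Iwasawa decomposition gives
\begin{equation}\label{rec1}
O(f;z_t(z'))=(\omega|\cdot|)\bigl((-t_1)^{n-1}\bigr)\,O(f_t;z').
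\end{equation}

Let $N$ and $\bar N$ be the upper and lower unipotent subgroups of $G$, with their standard characters $\psi$. For diagonal $\alpha,\beta$ let $I(f;\alpha,\beta)$ be the integral over $(x,y)\in N\backslash G\times\bar N\backslash G$, against $\mu_1(\det x)\mu_2(\det y)^{-1}$, of
\[
\int_{N^2\times\bar N^2}f\bigl((n_1\alpha\bar n_1,\ n_2\beta\bar n_2,\ {}^te_n,\ e_n)\cdot(x,y)\bigr)\,\frac{\psi(n_1)\psi(\bar n_1)}{\psi(n_2)\psi(\bar n_2)}.
\]
For $\alpha=\diag(\alpha',t_1)$ and $\beta=\diag(\beta',t_2)$ we have
\begin{equation}\label{rec2}
I(f;\alpha,\beta)=|\det\beta'|\,I(\cF f_t;\alpha',\beta').
\end{equation}
To see this, write $x=\diag(x',1)d(a)\kappa$ and $y=\diag(y',1)d(b)^{-1}\kappa'$. The measure acquires the factor $|ab|^{n-1}|\det y'/\det x'|$. Write the last columns of the $n_i$ as $x'u_i$ and the last rows of the $\bar n_i$ as $u_i'y'^{-1}$. Then substitute $u_1-u_2=B'\bw'$ and $u_1'-u_2'=\bv'B'$, where $B'$ is the second matrix in the integrand of rank $n-1$. The character in these variables is the kernel of $\cF$ at $({}^te_{n-1}x',y'^{-1}e_{n-1})$, and the remaining modulus is $|\det x'/\det y'|\,|\det B'|^2=|\det\beta'|\,|\det B'|$. This also proves, by induction, that the outer integral converges absolutely.

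Finally let $\tilde f(A,B,\bv,\bw)=\hat f({}^tA^{-1},{}^tB^{-1},\bv,\bw)$, where $\hat f$ is the ordinary Fourier transform in $(\bv,\bw)$. Let $\tilde O$, $\tilde I$, $\tilde U$ be formed with the characters $\nu_i^{-1}$. The point $\tilde z=({}^tA^{-1},{}^tB^{-1},{}^t(B\bw),{}^t(\bv B))$ has invariants $(\vartheta^{-1},Q)$. We have $\Delta_1(\tilde z)=\pm\det B(\det X)^{1-n}\Delta_2(z)$, and the same with the indices exchanged. A change of variables gives
\begin{equation}\label{dual}
\tilde O(\tilde f;\tilde z)=\omega\bigl(\pm H(\det X)^{1-n}\bigr)^{-1}|\det X|^{1-n}\,O(\cF f;z),
\end{equation}
where $H=\Delta_1\Delta_2\det B=N(Q)\,\mathrm{disc}\,P$.

The factors in \eqref{rec1}, \eqref{rec2} and \eqref{dual} involve only the global characters $\omega$ and $|\cdot|$. At rational points they can therefore be moved to the places in $S$.

\subsection{The places in $S$}
For $v\in S$ fix an open subgroup $\cU\subseteq\mathcal O_v^\times$ on which $\omega_v$ is trivial, and elements $\alpha_i^0,\beta_i^0\in k_v^\times$, $1\le i\le n$. Let $\eta$ be a unitary Hecke character, sufficiently ramified at $S$ in terms of these data, with conductor exponent $a(\eta)$ at $v$. By stability of $\epsilon$-factors \cite[Lemme 4.16]{Del} there is $c\in k_v^\times$, with $|c|\asymp q_v^{2a(\eta)}$, such that
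\begin{equation}\label{stab}
w_0\bigl(\eta^{\mp1}1_{y\cU}\bigr)=C\,\eta^{\pm1}1_{cy^{-1}\cU}
\end{equation}
in the Kirillov model of every generic representation of $\GL_2(k_v)$ with bounded conductor and central character $\omega_v$ or $\omega_v^{-1}$. Here and below $C$ denotes various non-zero constants, which depend on the representation only through its central character. To check \eqref{stab}, take Mellin transforms: a further twist by a character $\xi$ trivial on $\cU$ multiplies the $\gamma$-factor by $\xi(c)^{-1}$.

Let $L/k$ be \'etale of degree at most $n$ and split at $S$, and let $\varphi$ be a product of functions as in \eqref{stab}. Proposition \ref{bc} 2) gives
\begin{equation}\label{vor}
\Theta_\varphi(W)=\Theta_{w_0\varphi}(w_0W).
\end{equation}
This also holds with $\pi$ replaced by $\pi^0=\omega\boxplus1$, because the Hecke $L$-functions that occur are ramified at $S$ and hence entire.

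\begin{lem}\label{geom}
Put $\tilde\alpha_i^0=c^n/\alpha^0_{n+1-i}$ and $\tilde\beta_i^0=c^n/\beta^0_{n+1-i}$. For $f\in\cS(Z_n(\A^S))$,
\[
\sum_{\alpha\in\alpha^0\cU^n,\ \beta\in\beta^0\cU^n}\eta_S(\det\beta)^{-1}I(f;\alpha,\beta)=C\sum_{\alpha\in\tilde\alpha^0\cU^n,\ \beta\in\tilde\beta^0\cU^n}\eta_S(\det\beta)\,\tilde I(\tilde f;\alpha,\beta).
\]
The sums are over rational diagonal matrices, with the conditions imposed at each $v\in S$. The same identity holds for $\pi^0$, with the same $C$.
\end{lem}
\begin{proof}
Write $\approx$ for equality up to a factor $1+O(|c|^{-1})$. Such factors are invisible to $\eta$ and to $\cU$. For $r\le n$, consider the $(P,Q)\in Y_r(k_v)$ for which $P$ has roots $p_i/q_i$, at which $Q$ takes the values $q_i$, with
\[
p_i\in c^{i-r}\alpha_i^0\,\cU,\qquad q_i\in c^{1-i}\beta^0_{r+1-i}\,\cU.
\]
Let $\Phi_r$ be $\eta(NQ)^{-1}$ on this set and zero elsewhere. Note that $p_i/p_{i+1}$ and $q_{i+1}/q_i$ are $O(|c|^{-1})$. We claim that in \eqref{cf} the polynomial $P'$ splits, and that
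\begin{equation}\label{mono}
t_1\approx p_r,\qquad t_2\approx q_1,\qquad\vartheta_i'\approx p_i/q_{i+1},\qquad Q_i'\approx1/q_{i+1}.
\end{equation}
Indeed $t_1=\sum p_i$ and $t_2=\sum q_i$. On the circle $|T|=|p_i/q_{i+1}|$, the function $\Tr(\vartheta Q/(T-\vartheta))$ is $p_i/T-q_{i+1}+O(|q_{i+1}/c|)$. Hensel's lemma gives the root $\vartheta'_i$, and the derivative there gives $Q_i'$. Conversely, if $(t,P',Q')$ is given by \eqref{mono}, the right side of \eqref{cf} is $T/p_i-1/q_i+O(|cq_i|^{-1})$ on $|T|=|p_i/q_i|$. In the same way this recovers a point of our set.

So, in the coordinates $(t,P',Q')$, $\Phi_r$ is a function of $t$ times a product of functions $\eta\,1_{y\cU}$ of the $Q_i'$, with each $\vartheta_i'$ restricted to a coset of $\cU$. By \eqref{stab}, applying $w_0$ in $Q'$ turns it into
\[
C\,1_{\alpha_r^0\cU}(t_1)\,1_{\beta_r^0\cU}(t_2)\,\eta(t_2)^{-1}\,\Phi_{r-1}.
\]
Now \eqref{rec1}, \eqref{vor} and \eqref{w0} give
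\[
U(\Phi_r,f)=C\sum_{t_1\in\alpha_r^0\cU,\ t_2\in\beta_r^0\cU}\eta_S(t_2)^{-1}\,U(\Phi_{r-1},\cF f_t).
\]
Iterating and using \eqref{rec2}, we find that $U(\Phi_n,f)$ is a constant times the left side of the lemma. (The iterated sum converges absolutely, as we shall see in \S\ref{spec}.)

On the other hand $U(\Phi_n,f)=U(w_0\Phi_n,\cF f)$ by \eqref{vor}. Applying $w_0$ and then inverting $\vartheta$ replaces $(p_i,q_i)$ by $(c/p_i,c/q_i)$, and $\eta$ by $\eta^{-1}$. After reversing the order of the roots, the result is the function $\tilde\Phi_n$ attached to $\tilde\alpha^0$, $\tilde\beta^0$ and $\eta^{-1}$. The factor in \eqref{dual} is constant on its support, since the roots have very different sizes. Hence $U(\Phi_n,f)=C\,\tilde U(\tilde\Phi_n,\tilde f)$, and this unfolds to the right side.
\end{proof}

\subsection{Proof of Proposition \ref{tensor}}\label{spec}
Choose $h_1,h_2\in C_c^\infty(G(k_S))$, supported on the open Bruhat cell, whose integrals over $N\times\bar N$ against $\psi^{\pm1}$ are the weights of $\alpha$ and $\beta$ on the left of Lemma \ref{geom}. Take $f=f_1(A)f_2(B)\phi_1(\bv)\phi_2(\bw)$. Let $K_i(x,y)$ be the Whittaker coefficient, for $N\times\bar N$, of the automorphic kernel of $h_i\otimes f_i$. Only the open cell contributes to it. So the left side of the lemma is
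\begin{equation}\label{kuz}
\iint K_1(x,y)K_2(x,y)\,\phi_1({}^te_nx)\,\phi_2(y^{-1}e_n)\,\mu_1(\det x)\,\mu_2(\det y)^{-1}\,dx\,dy,
\end{equation}
integrated over $(N\backslash G\times\bar N\backslash G)(\A^S)$.

Let $\mathfrak A$ be the set of isobaric sums of unitary cuspidal representations of total degree $n$. The residual spectrum is not generic. So the spectral decomposition and uniqueness of Whittaker models give
\[
K_1(x,y)=\int_{\mathfrak A}\mathcal B_\sigma(h_1)\prod_{v\notin S}\sum_W(\sigma_v(f_{1,v})W)(x_v)\,W^\vee(y_v)\,d\sigma,
\]
and similarly for $K_2$. Here $\mathcal B_\sigma$ is the Bessel distribution of $\sigma_S$, and $W,W^\vee$ run over dual bases of the Whittaker models for $N$ and $\bar N$. The measure is equivalent to Lebesgue measure on each component of $\mathfrak A$.

Both the geometric and the spectral expansion, taken with absolute values, are dominated by a gauge. Indeed they have polynomial growth with exponent independent of $f_i$ (use Cauchy--Schwarz for the spectral one), and the smoothness of $f_i$ then gives rapid decay in the simple roots. Replacing $f_2$ by $f_2|\det|^u$ multiplies $K_2$ by a constant times $|\det x/\det y|^{-u}$. So we may introduce an arbitrarily high power of $|\det x/\det y|$ into \eqref{kuz}, after which everything converges absolutely.

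Let $\mathfrak A^1\subset\mathfrak A$ consist of the representations trivial on the central $\R_{>0}$, and put $\sigma_u=\sigma\otimes|\det|^u$. Then \eqref{kuz} is the integral over $(\sigma,\tau)\in\mathfrak A^1\times\mathfrak A^1$ of
\begin{equation}\label{inner}
\int_{\re u_1=0}\int_{\re u_2=R}\mathcal B_{\sigma_{u_1}}(h_1)\,\mathcal B_{\tau_{u_2}}(h_2)\prod_{v\notin S}J_v(\sigma_{u_1},\tau_{u_2})\,du_2\,du_1,\qquad R\gg0.
\end{equation}
After the substitution $y\mapsto{}^ty^{-1}$, $J_v$ is a sum of products of two Rankin--Selberg integrals at $s=\frac12+u_1+u_2$, one for $\sigma_v\times\tau_v\nu_{1,v}$ and one for $\sigma_v\times\tau_v\nu_{2,v}$. For unramified data it is $L(s,\pi_v\times\sigma_v\times\tau_v)$. The right side of Lemma \ref{geom}, indexed by contragredients, has the same form, with the dual integrals at $1-s$ and with $\re u_2=-R$.

We may convolve $f_1$ and $f_2$ with spherical Hecke operators outside a finite set of places, each translated by $\R_{>0}$ so as to be supported on $|\det|=1$. This multiplies \eqref{inner} and its dual by the same bounded function of $(\sigma,\tau)$. These functions span a self-adjoint algebra that separates points \cite{JS}. By Stone--Weierstrass, \eqref{inner} equals its dual for almost every $(\sigma,\tau)$.

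Translating the $f_i$ by $\R_{>0}$ inserts a factor $y_1^{u_1}y_2^{u_2}$. By Fourier inversion in $y_1$ we may set $u_1=0$. The two integrals over $u_2$ then define the same function of $y_2$, which must decay rapidly at both $0$ and $\infty$. So both integrands extend to one entire function, bounded in vertical strips. We now use the local functional equations, and the fact that each local $L$-factor is a finite sum of local integrals \cite{JPSS,Jac}. At infinity we take the $f_i$ to be Gaussian in the logarithm of the central variable. Let $\Lambda^S$ denote the product of the $L$-factors at all places outside $S$, including the infinite ones. We conclude the following, for almost every $(\sigma,\tau)$ with $\mathcal B_\sigma(h_1)\mathcal B_\tau(h_2)\ne0$. The function $\Lambda^S(s,\pi\times\sigma\times\tau)$ is entire, of finite order in strips, and
\begin{equation}\label{fe}
\Lambda^S(s,\pi\times\sigma\times\tau)=\varepsilon(s)\,\epsilon^S(s,\pi\times\sigma\times\tau)\,\Lambda^S(1-s,\tilde\pi\times\tilde\sigma\times\tilde\tau).
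\end{equation}
Here $\varepsilon(s)$ is a constant times an exponential, because $|\det|$ is constant on the supports of the weights at $S$. It is the same for $\pi$ as for $\pi^0$. For $\pi^0$ the functional equation is known by Rankin--Selberg theory, so
\[
\varepsilon(s)=\prod_{v\in S}\gamma(s,(\sigma_v\omega_v\boxplus\sigma_v)\times\tau_v,\psi_v).
\]

Define $\Pi_v$ as in the proposition for $v\notin S$, and put $\Pi_v=\sigma_{0,v}\omega_v\boxplus\sigma_{0,v}$ for $v\in S$. By the converse theorem \cite[Theorem 2.1]{CKPS} it suffices to find one $\eta$ with the following property. For every unitary cuspidal $\tau_0$ of degree less than $2n_0$ that is unramified at $S$, the completed function $L(s,\Pi\times\tau_0\eta)$ and its dual are entire, bounded in strips, and related by the standard functional equation.

Let $n$ be the larger of the degrees of $\sigma_0$ and $\tau_0$. Enlarge the other one to degree $n$ by adding characters $|\cdot|^{\lambda_j}$, $\lambda_j\in i\R$. Call the results $\sigma$ and $\tau'$, and put $\tau=\tau'\eta$. (Normalising them to lie in $\mathfrak A^1$ only shifts $s$.) The Bessel distribution of an irreducible generic representation is non-zero on the open cell, by the group case of \cite{AGK}. Also $\mathcal B_\tau(h_2)$ is, up to a non-zero factor, the value of $\mathcal B_{\tau'}$ at a function that does not depend on $\eta$. Suitably normalised, this value is a polynomial in the Satake parameters of $\tau'_S$, and $\mathcal B_\sigma(h_1)$ is analytic in $\lambda$. By the Hilbert basis theorem, finitely many choices of $(\cU,\alpha^0,\beta^0)$ therefore suffice to make $\mathcal B_\sigma(h_1)\mathcal B_\tau(h_2)\ne0$ for every $\tau_0$ and almost every $\lambda$. Choose $\eta$ sufficiently ramified for all of these choices. We also require the $L$-factors at $S$ to be trivial and the $\epsilon$-factors at $S$ to be stable.

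Now $\Lambda^S(s,\pi\times\sigma\times\tau)$ is $L(s,\Pi\times\tau_0\eta)$ times translates, by the $\lambda_j$, of $L(s,\pi\times\tau_0\eta)$ or of $L(s,\pi\times\sigma_0\eta)$. These are entire Rankin--Selberg $L$-functions, and by stability their functional equations have the form \eqref{fe}. Dividing by them gives the required functional equation. A pole of the quotient would be a zero of the product of the translates for almost every $\lambda$, which is impossible. An entire quotient of functions of finite order has finite order, so Phragm\'en--Lindel\"of gives boundedness in strips. \qed

\subsection{Proof of Theorem \ref{sym}}\label{sympf}
Suppose first that $k$ is totally complex. Consider the cuspidal representations that are unramified outside $S$ and whose Satake parameters have absolute value $1$. If $\sigma$ is one of them, then $\pi\boxtimes\sigma$ is an isobaric sum of such representations. The multiplicity of $\tau$ in it is the order of the pole of $L^S(s,\pi\times\sigma\times\tilde\tau)$ at $s=1$, so it equals the multiplicity of $\sigma$ in $\tilde\pi\boxtimes\tau$. These multiplicities define a bipartite graph on two copies of our set. Take the connected component of the trivial representation.

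At each vertex, the degrees of the neighbouring representations add up to twice its own degree. By \cite{HPR} the graph is then a Euclidean diagram, $A_\infty^\infty$, $D_\infty$ or the half-line $A_\infty$. In all cases but the last, the degrees are bounded and there are $O(m)$ vertices within distance $m$. Let $N_m(\sigma)$ be the multiplicity of $\sigma$ in the $m$-fold product $\pi\boxtimes\tilde\pi\boxtimes\cdots$. In those cases Cauchy--Schwarz gives $\sum N_m(\sigma)^2\gg4^m/m$. But this sum is the Dirichlet mean of $|2\cos\theta_v|^{2m}$ over the primes of $k$. By the Sato--Tate theorem over $F$ \cite{BLGG}, it is at most
\[
[k:F]\int(2\cos\theta)^{2m}d\mu_{ST}\ll4^mm^{-3/2}.
\]
So the graph is $A_\infty$. This says that there are cuspidal $\Pi_m$ with $\pi\boxtimes\Pi_m=\Pi_{m+1}\boxplus\Pi_{m-1}\omega$, and 1) and 2) follow.

For 3), let $v\in S$ and let $s_0$ bound the slopes (ramification breaks) of the parameter of $\pi_v$. It suffices to show, by induction, that $s_0$ bounds the slopes of every $\Pi_{m,v}$. Suppose this first fails for $\Pi_{m+1,v}$. Choose a tame Galois extension of $k_v$, and a character of it whose slope, normalised over $k_v$, is not a slope of $\Pi_{m+1,v}$ and lies strictly between $s_0$ and the largest one. Realise the extension as a completion of a solvable extension of $k$. Extend the character to a Hecke character that is highly ramified at the other places above $S$. After base change \cite{AC} and twisting, the $L$-functions of $\Pi_{m+1}\boxplus\Pi_{m-1}\omega$ and of $\pi\times\Pi_m$ have the same local factors outside $S$. By their functional equations and stability, their $\gamma$-factors agree at the chosen place. But these are monomials whose Swan conductors differ, a contradiction.

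Now let $k$ be arbitrary, and put $k_p=k(\sqrt{-p})$ for odd primes $p$ unramified in $k$. Choose $p_0$ so that the places above $S$ split in $k_{p_0}$. The representation $\Pi_m$ over $k_{p_0}$ is Galois invariant, so it descends to $k$ \cite{AC}. For $p\ne p_0$, the base change of this descent to $k_p$ is $\Pi_m\otimes\varepsilon_0^{e(p)}$, where $\varepsilon_0$ is the character of $k_{p_0}/k$. Compare these over $k_pk_{p'}$, where $\Pi_m$ has no quadratic self-twist because all its base changes are cuspidal. We find that $e(p)$ is independent of $p$, so after a twist it is $0$. Every finite place of $k$ splits in $k_p$ for infinitely many $p$, which gives 1). Base change to $k_{p_0}$ gives 2) and 3). \qed

\section{Abelian Surfaces with totally real moduli}\label{sec6}

We now prove Theorem \ref{main}. Let $V=V_\ell(A)\otimes\overline\Q_\ell$. Each factor $\SU(2)$ of the identity component of $ST_A$ corresponds to a non-CM factor $B$ together with an embedding of the centre of $\mathrm{End}^0(B)$. It thus gives a two-dimensional representation $\rho_i$ of $G_{F_B}$. There are at most two of these.

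\subsection{Reduction to a cyclic extension}
Choose one field $F'$ as in Lemma \ref{robust} for all the $\rho_i$. Choose a finite Galois extension $M/K$, containing $F'$, with the following properties. The monodromy group over $M$ is connected, each $\det\rho_i$ is cyclotomic on $G_M$, and $V|_{G_M}$ is a sum of characters and copies of the $\rho_i$.

We use Deuring's reduction. Let $g\in\mathrm{Gal}(M/K)$ have conjugacy class $[g]$ and fixed field $k$. For a bounded class function $\varphi$ on $ST_A$,
\[
\sum_{q_v\le x,\ Frob_v\in[g]}\varphi(s(v))=\frac{\#[g]\cdot[M:k]}{[M:K]}\sum_{q_w\le x,\ Frob_w=g}\varphi(s(w))+O(\sqrt x),
\]
where $w$ runs over primes of $k$. The condition $Frob_w=g$ is detected by the characters of the cyclic group $\mathrm{Gal}(M/k)$. There are two cases.

\emph{Case (a): $g$ fixes each factor $\SU(2)$.} Then $k$ contains each $F_B$, and $F'/(k\cap F')$ is cyclic. So Lemma \ref{robust} and Theorem \ref{sym} give families $\Pi_{i,m}$ over $k$. If there are two, they satisfy the hypothesis of \S\ref{sec3}. Otherwise we would have $\chi_m(\theta_1)^2=\chi_m(\theta_2)^2$ at almost all primes, contradicting the fact that the monodromy group contains $\SL_2\times\SL_2$.

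As $M/k$ is cyclic, $V|_{G_k}$ is a sum of twists of the $\rho_i$ by characters of $\mathrm{Gal}(M/k)$, and of representations induced from algebraic characters of intermediate fields. Fix square roots of the $\omega_i(g)$, so that $\theta_i(w)\in[0,\pi]$ is defined when $Frob_w=g$. For such $w$, a summand of the first kind contributes to $s(w)$ the eigenvalues $\zeta e^{\pm i\theta_i(w)}$, with $\zeta$ a fixed root of unity. A summand of the second kind, of dimension $j$, contributes all the $j$th roots of $\xi(w)$. Here $\xi$ is the unitary Hecke character of $k$ obtained from the inducing character by transfer.

Let $\Lambda$ be generated by these $\xi$ and the characters of $\mathrm{Gal}(M/k)$. Its elements are unitary normalisations of algebraic characters, so none is a non-trivial power of the norm.

\emph{Case (b): $g$ exchanges two factors $\SU(2)$.} This occurs only in type $\mathbf B[C_2]$. Let $k'/k$ be the quadratic subextension of $M$. Then $V$ is induced from a twist of $\rho_1|_{G_{k'}}$ with cyclotomic determinant, and we replace $\rho_1$ by that twist. As in case (a), we get a family $\Pi_{1,m}$ over $k'$, which together with its conjugate satisfies the hypothesis of \S\ref{sec3}. If $Frob_w=g$, then $w$ is inert in $k'$. The characteristic polynomial of $s(w)$ is $T^4-2\cos\theta(w)\,T^2+1$, where $\theta(w)$ is the angle of $\rho_1$ at the prime above $w$. The coefficient of $\mathrm{As}\,\Pi_{1,m}$ at $w$ is $\chi_m(\theta(w))$.

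\subsection{Equidistribution}
If $r$ factors through the component group, \eqref{weyl} is Chebotarev's theorem. Otherwise $r$ has no vector fixed by the identity component. Extend it to an algebraic representation of the monodromy group, as in \cite[\S4.1]{Joh}, and let $R$ be an irreducible constituent of the resulting representation of $G_k$.

If $R|_{G_M}$ is reducible, then $R$ is induced from a proper subgroup containing $G_M$, and its trace vanishes on the coset of $g$. Suppose that $R|_{G_M}$ is irreducible. Then it is a twist of $\Sym^a\rho_1\otimes\Sym^b\rho_2$, absent factors being omitted. Schur's lemma, applied to the commutator subgroup of $G_M$, now determines $R$ up to a character. In case (a), $R$ is a twist of $\Sym^a\rho_1\otimes\Sym^b\rho_2$ by an algebraic character, which we may add to $\Lambda$. In case (b), $a=b\ge1$ and $R$ is, up to a Tate twist, a twist of the tensor induction of $\Sym^a\rho_1$ by a character of $\mathrm{Gal}(M/k)$. Corollaries \ref{pnt} and \ref{asai} apply to all twists of $R$ by characters of $\mathrm{Gal}(M/k)$. They show that the normalised traces of $R$ over the $w$ with $Frob_w=g$ sum to $o(x/\log x)$. This proves \eqref{weyl}.

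\subsection{The error term}
In case (a), the condition $(\phi_1,\phi_2)\in I_1\times I_2$ is a Boolean combination of boundedly many conditions of the form ``$\theta_i(w)$ lies in an interval'' or ``$\xi(w)$ lies in an arc''. So it suffices to treat a product of such indicator functions, with at most one factor for each $\theta_i$.

Let $\mu$ be the product of the measures $\mu_{ST}$ and the invariant probability measure on the coset of $\mathrm{Hom}(\Lambda,\mathrm U(1))$ determined by $g$. Consider a combination of functions $\chi_a(\theta_1)\chi_b(\theta_2)\xi$ with $(a+1)(b+1)\le D$ and $\|\xi\|\ll\log x$, whose coefficients are $(\log x)^{O(1)}$. By Corollary \ref{pnt} and the prime ideal theorem, its average over the $w$ with $q_w\le x$ and $Frob_w=g$ is its integral against $\mu$, plus $O(1/\log x)$.

For an arc $I$ and $n\ge1$, Selberg's polynomials \cite[Chapter 1]{Mon} give uniformly bounded trigonometric polynomials $f,e$ of degree less than $n$ with
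\[
|1_I-f|\le e\quad\text{everywhere},\qquad\int e\ll1/n.
\]
For intervals in $[0,\pi]$ they may be taken even. They are then combinations of $\chi_0,\dots,\chi_{n-1}$ with bounded coefficients.

A condition on a character $\xi$ of finite order is exactly a polynomial in $\xi$. For $\xi$ of infinite order take $n=\lceil\log x\rceil$; replacing the indicator by $f$ changes both the average and the integral by $O(1/\log x)$. If there is at most one angle $\theta_i$, take $n=\lfloor D\rfloor$ for it. The total error is $O(1/D)$, as claimed for types $\mathbf C$, $\mathbf D$, $\mathbf E$ and $\mathbf F$.

If there are two angles, with intervals $I$ and $I'$, we use Smolyak's hyperbolic cross construction \cite{Smo}. Let $f_j,e_j$ and $f_j',e_j'$ be the polynomials for $I$ and $I'$ with $n=2^j$. Put $f_{-1}=0$ and $e_{-1}=1$. Let $2^l\le D<2^{l+1}$, and set
\[
\Sigma=\sum_{j=0}^l(f_j-f_{j-1})(\theta_1)\,f'_{l-j}(\theta_2).
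\]
Then $1_I1_{I'}-\Sigma=(1_I-f_l)1_{I'}+\sum_j(f_j-f_{j-1})(1_{I'}-f'_{l-j})$. Hence
\[
|1_I1_{I'}-\Sigma|\le e_l(\theta_1)+\sum_{j=0}^l(e_j+e_{j-1})(\theta_1)\,e'_{l-j}(\theta_2).
\]
Both $\Sigma$ and the right side involve only terms with $(a+1)(b+1)\le D$, and the right side has integral $O(l2^{-l})$. The error is therefore $O(\log D/D)$, as claimed for type $\mathbf B[C_1]$.

In case (b) the condition restricts $\theta(w)$ to an interval. By Corollary \ref{asai} we may take $n=\lfloor\sqrt D\rfloor$. The error is $O(D^{-1/2})$, as claimed for type $\mathbf B[C_2]$.

Summing over the classes $[g]$ gives the asserted estimate, with $\mu_A$ replaced by some probability measure on $[0,\pi]^2$ that does not depend on $x$. That measure is the weak limit of the distributions of $(\phi_1,\phi_2)$, so it equals $\mu_A$ by the equidistribution already proved. \qed

\end{document}
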